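# An Oblivious RAM Lower Bound for Online Reads

Claude

*Autonomous unpublished manuscript*

## Abstract

The known cell-probe lower bounds for oblivious RAM (ORAM) need writes. Weiss and Wichs asked whether there is a lower bound for online reads, and showed that an unrestricted one would require a breakthrough on sorting circuits or locally decodable codes. We prove an unconditional lower bound for schemes with near-linear server space.

A read-only ORAM for $N$ items, with $S$ server cells of $w$ bits and $m$ bits of client memory, needs
$$\Omega\!\left(\frac{\log (N/m)}{\log (Sw/N)}\right)$$
amortized probes per read. For quasilinear space, polylogarithmic cell size and $m\le N^{1-\varepsilon}$, this is $\Omega(\log N/\log\log N)$, within a factor $\log\log N$ of optimal. The bound allows arbitrary encodings, adaptive probes, reads that rewrite the server memory, computational security and constant error. We also show that constant bandwidth overhead is possible when items are much larger than cells.

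## 1. Introduction

An ORAM lets a client access an array on an untrusted server so that the probed addresses reveal nothing about the requests. In a *read-only* ORAM the array never changes. Requests arrive online, and the client may re-encode and rearrange the server memory while serving them.

### Previous results

Goldreich and Ostrovsky [GO96] proved an $\Omega(\log N)$ lower bound that covers read-only ORAM. It assumes statistical security and the "balls and bins" model, in which items are moved but never encoded; see [BN16].

Larsen and Nielsen [LN18] removed both assumptions for read/write ORAM. For $r$-bit items they proved a bound of $\Omega((r/w)\log(Nr/m))$ probes per operation. Jacob, Larsen and Nielsen [JLN19] proved the same bound for stacks, queues, deques, priority queues and search trees. Later work covers differential privacy [PY19], hidden operation boundaries [HKKS19], several servers [LSY20], near-neighbor search [LMWY20] and large cells [KL21]. All of these proofs write random data and later retrieve it. They give no bound for a long sequence of reads.

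Weiss and Wichs [WW18] posed the read-only question and identified a barrier. Assuming one-way functions, small sorting circuits and very good locally decodable codes, they built a read-only ORAM with $o(\log N)$ overhead. Their server stores a locally decodable encoding of the data, so the barrier leaves room for a bound that depends on space. To our knowledge, no superconstant lower bound was known for read-only ORAM with arbitrary encodings, even with linear space.

### New results

**Theorem 1.** There are absolute constants $c_0,C_0>0$ with the following property. Consider a read-only ORAM for $N\ge4$ items, with $S\ge N$ cells of $w\ge\log S$ bits and $m\ge1$ bits of client memory. Suppose that
$$\Lambda:=\frac{\log(N/m)}{\log(Sw/N)}\ge C_0 .$$
Then on every sequence of $T\ge N$ reads, with uniformly random one-bit items, the expected number of probes is at least $c_0\Lambda T$.

A scheme for longer items can also store one-bit items, so the bound holds for every item size. For $m\le N^{1-\varepsilon}$ it has two consequences.

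* If $S\le N\,\mathrm{polylog}\,N$ and $w\le\mathrm{polylog}\,N$, reads cost $\Omega(\log N/\log\log N)$ probes.
* If $Sw\le N^{1+o(1)}$, reads cost $\omega(1)$ probes.

For comparison, OptORAMa [AKL+20] uses $O(\log N)$ probes and linear space with word-size items. When cells are polylogarithmically larger than items, $O(\log N/\log\log N)$ probes suffice [AEKL25]. Both constructions also support writes. Thus, with word-size items and near-linear space, giving up writes saves at most a factor $O(\log\log N)$.

Unlike the bound of [LN18], Theorem 1 has no factor $r/w$. That factor cannot be included in general.

**Theorem 2.** For every $N\ge2$ there is a perfectly correct, perfectly oblivious read-only ORAM for $N$ items of $r=w\cdot N^{O(N)}$ bits that uses $O(Nr)$ server bits, $O(r)$ client bits and $O(r/w)$ amortized probes per read. Without the bound on server space, $r=w\cdot N^{O(\log\log N)}$ suffices.

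We do not close the $\log\log N$ gap. Theorem 1 also gives nothing for space $N^{1+\Omega(1)}$, the regime of the hypothetical constant-query codes behind the Weiss–Wichs barrier.

### The idea

We start from the method of [LN18, JLN19], which builds on the information transfer technique of [PD06]. Probes are charged to the nodes of a tree over time. A fast scheme has a time scale across which little information flows, and obliviousness carries this property from one request sequence to all others.

With writes, the lack of flow contradicts correctness. With reads alone, correctness requires no flow at all. We show instead that *security requires the history of requests to flow*. The argument has three parts.

1. With small space, reads of an item keep returning to relatively few cells (Section 4).
2. At some time scale, the client cannot tell whether an earlier read of the same item has already used such a cell (Sections 5 and 6).
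3. Two reads of the same item then share a cell too often, and an adversary who knows which requests are repeats can see this (Section 7).

The main difficulty is adaptivity. Collisions are rare, so the client might leave marks in other cells that divert exactly those reads that would collide. Lemmas 2 and 3 rule this out.

## 2. The model

We use the oblivious cell-probe model of [LN18, JLN19]. Logarithms are base 2.

The data is $D\in\{0,1\}^N$. Between reads the client keeps an $m$-bit state. It also has free access to a secret random string $R$ and to the number of reads so far. Setup is free and unobserved: the initial state and server memory are arbitrary functions of $D$ and $R$.

On a request $x\in[N]$, the client adaptively probes distinct cells. It then outputs an answer, overwrites any of the probed cells, and updates its state. Computation and temporary storage within a read are unlimited. A scheme that interleaves reads and writes of cells can be put in this form by buffering. We extend the procedure arbitrarily so that it is defined for all states and cell contents.

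The *access pattern* lists the addresses probed by each read, in order. As in [LN18, JLN19], the boundaries between reads are visible and the cell contents are not. We require two properties.

* **Correctness.** For every $D$ and every request sequence, each answer is correct with probability at least $2/3$.
* **Obliviousness.** For every $D$ and all $y,z\in[N]^T$, no circuit of size $\mathrm{poly}(T,S,w)$ distinguishes the access patterns of $y$ and $z$ with advantage greater than $1/100$.

The proof uses only three explicit tests. By averaging, obliviousness also holds when $D$, $z$ and the test are jointly random and independent of $R$.

## 3. Setup for the proof of Theorem 1

Set
$$g=\lceil Sw/N\rceil^3,\qquad \beta=g^{21},\qquad H=\left\lfloor\frac{\log(N/m)}{\log\beta}\right\rfloor-1,\qquad q=\lfloor H/30\rfloor,\qquad L=m\beta^H .$$
Then $q=\Theta(\Lambda)$, $L\le N/\beta$, and
$$w,\ \log N,\ H+1,\ q\ \le\ g^{1/3}.$$
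Taking $C_0$ large makes $g$, $H$ and $q$ large. Every $o(1)$ below tends to zero as $\Lambda\to\infty$, uniformly in all other quantities.

Fix $y\in[N]^T$ and let $D$ be uniform. We show that every $L$ consecutive reads of $y$ cost more than $qL/1000$ probes in expectation. Summing over $\lfloor T/L\rfloor$ disjoint segments then proves the theorem.

**Assume for contradiction that some segment costs at most $qL/1000$ in expectation.** Number its reads $1,\dots,L$. We treat the earlier reads as part of the setup. The later requests stay as in $y$ and play no role.

### The hard distribution

Choose independent uniform *pointers* $u_1,\dots,u_L\in[2L]$. If $u_\tau<\tau$, put $z_\tau=z_{u_\tau}$. Otherwise choose $z_\tau\in[N]$ uniformly and independently.

A *run* is an outcome of $(D,R,u,z)$. Its *actual reads* serve $z_1,\dots,z_L$. The *past at time $\tau$* consists of $D$, $R$ and all $(u_\sigma,z_\sigma)$ with $\sigma<\tau$. For every $x$,
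$$\Pr[z_\tau=x\mid\text{past at time }\tau]\ge\frac1{2N}.\tag{1}$$
A run is *cheap* if its actual reads make at most $qL$ probes in total.

### Hypothetical reads

In a given run, a *pair* $(\tau,x)\in[L]\times[N]$ stands for the read that would take place if $x$ were requested after $z_1,\dots,z_{\tau-1}$. The pair is *short* if this read makes at most $q$ probes. Let $P(\tau,x)$ be its list of probed cells, truncated to the first $q$.

The *mass* of a set of pairs is its size divided by $N$. The set of all pairs has mass $L$.

### The tree

Build a complete $\beta$-ary tree of depth $H$ whose nodes are time intervals. The root is $[L]$, the children of a node split it into equal intervals, and the leaves have length $m$. A node $V$ is *light* if its actual reads make at most $g|V|$ probes.

For $\tau\in V$, let $F_V(\tau,x)$ be the sublist of $P(\tau,x)$ consisting of the cells that no actual read in $V$ has probed before time $\tau$. Both lists are determined by the past at time $\tau$. For a cell $c$, define
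$$\mu_V(x,c)=\frac{|\{\tau\in V:c\in F_V(\tau,x)\}|}{|V|},\qquad \lambda_V(c)=\operatorname{mass}\{(\tau,x):\tau\in V,\ c\in P(\tau,x)\}.$$
Since the lists have length at most $q$,
$$\sum_c\mu_V(x,c)\le q,\qquad\sum_c\lambda_V(c)\le q|V|.\tag{2}$$
If $J$ is a child of $V$, then $\lambda_J\le\lambda_V$, and $F_V(\tau,x)\subseteq F_J(\tau,x)$ for $\tau\in J$.

## 4. Small space forces heavy cells

Call $(\tau,x)$ *heavy* if some $c\in F_{[L]}(\tau,x)$ has $\mu_{[L]}(x,c)\ge g^{-q-1}$.

**Lemma 1.** With probability at least $1/10$, the run is cheap and its heavy pairs have mass at least $L/25$.

The proof uses cell sampling, as in [KT00, PTW10].

*Proof.* Draw a run and an independent uniform pair $(\tau,x)$.

On $y$, the segment makes more than $qL$ probes with probability at most $1/1000$. A uniformly chosen read of the segment makes more than $q$ probes with probability at most $1/1000$. Apply obliviousness to $z$, and then to $z$ with its $\tau$-th request replaced by $x$. Together with correctness, this gives
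$$\Pr[\text{not cheap}]\le0.011,\qquad\Pr[\text{not short}]\le0.011,\qquad\Pr[(\tau,x)\text{ answers wrongly}]\le\tfrac13.\tag{3}$$

We now compress $D$. The encoder and decoder share $R,u,z$ and a random set $U$ that contains each cell independently with probability $1/g$. The message says whether the run is cheap. If it is, the message also contains:

* the initial client state;
* the contents returned by all actual probes;
* the initial contents of the cells in $U$.

Pad the message to $1+m+qLw+|U|w$ bits. Its expected length is $o(N)$. The bits of $D$ are uniform and independent of the shared randomness. By subadditivity of entropy and Fano's inequality, any decoder therefore guesses $D_x$, for uniform $x$, with probability at most $1/2+o(1)$.

Consider the following decoder for cheap runs. It replays the actual reads, so at each time it knows the client state and the current contents of all cells probed so far. For each $\tau$ it tries to execute $(\tau,x)$. It gives up if the read needs more than $q$ probes, or needs a cell that is neither previously probed nor in $U$.

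If the execution finishes, the decoder *accepts* $\tau$ with probability $g^{-(q-|F_{[L]}(\tau,x)|)}$, using an independent coin. It outputs the answer of a uniformly random accepted time, or $0$ if there is none.

Fix a cheap run and an item $x$, and put $M=Lg^{-q}$, which tends to infinity. Each short pair is accepted with probability exactly $g^{-q}$, and no other pair is accepted. So the number $X$ of accepted times has $\mathbb EX\le M$.

Suppose that $\alpha L$ times $\tau$ give a pair that is short, correct and not heavy. Let $Y$ count the accepted ones among them, so that $\mathbb EY=\alpha M$. Two acceptance events are independent if their lists $F_{[L]}$ are disjoint. The list of a non-heavy pair meets the lists of at most $qLg^{-q-1}=qM/g$ times. Hence
$$\operatorname{Var}Y\le M(1+qM/g)=o(M^2).$$

By Chebyshev's inequality, for some $\eta=o(1)$ the event $\mathcal E=\{Y\ge(\alpha-\eta)M\}$ has probability at least $1-\eta$. If $\alpha>\eta$, Cauchy–Schwarz shows that the decoder succeeds with probability at least
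$$\mathbb E\!\left[\mathbf 1_{\mathcal E}\frac YX\right]\ge(\alpha-\eta)M\,\frac{\Pr[\mathcal E]^2}{\mathbb EX}\ge\alpha-3\eta .$$
The bound $\alpha-3\eta$ is trivial if $\alpha\le\eta$. Averaging over the run and $x$ gives
$$\Pr[\text{cheap, short, correct and not heavy}]\le\tfrac12+o(1).$$

Together with (3), this yields $\Pr[\text{cheap and heavy}]\ge\frac16-0.022-o(1)\ge0.14$. Runs whose heavy mass is below $L/25$ contribute at most $0.04$ to this probability. The lemma follows. ∎

## 5. Choosing a time scale

Put $\theta=g^{-12}$. Let $V$ be a non-leaf node, let $\tau\in V$, and let $J$ be the child containing $\tau$. The pair $(\tau,x)$ is *good at $V$* if the following hold.

* **(G1)** $V$ and $J$ are light.
* **(G2)** $F_V(\tau,x)=F_J(\tau,x)$.
* **(G3)** No $c\in P(\tau,x)$ has $\lambda_J(c)<\theta\le\lambda_V(c)$.
* **(G4)** Some $c\in F_V(\tau,x)$ satisfies $\mu_J(x,c)\le g^4\mu_V(x,c)$, and every $h$ before $c$ in $F_J(\tau,x)$ satisfies $\mu_J(x,h)\le g^{-24}\mu_V(x,c)$.

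For each pair that is good at $V$, fix one cell as in (G4) and call it the *pivot*.

Condition (G2) is the information transfer condition: no probe in $P(\tau,x)$ is charged to $V$. Condition (G4) says that the pivot is not concentrated in $J$, and that for reads of $x$ each fresh cell leading to it is much rarer than the pivot itself.

**Lemma 2.** In a cheap run with heavy mass at least $L/25$, there is a depth $i<H$ such that the pairs that are good at their depth-$i$ node have mass at least $L/100$.

*Proof.* Discard all pairs whose time lies in some non-light node. Their mass is at most $(H+1)qL/g=o(L)$.

Also discard $(\tau,x)$ if, for some node $V$ with a child $J\ni\tau$, some $c\in F_J(\tau,x)$ has $\mu_J(x,c)<\mu_V(x,c)/g$. For fixed $J$ and $x$, the number of such times is at most the sum of $|J|\mu_J(x,c)$ over these cells. By (2), this is at most $q|J|/g$. The total discarded mass is again $o(L)$.

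Take a remaining heavy pair $(\tau,x)$, and let $V_0\supset\dots\supset V_H$ be the nodes containing $\tau$. Let $\operatorname{pos}(c)\in[q]$ be the position of $c$ in $P(\tau,x)$, and define
$$s_i=\max_{c\in F_{V_i}(\tau,x)}\ \mu_{V_i}(x,c)\,g^{-28\operatorname{pos}(c)} .$$
Heaviness gives $s_0\ge g^{-29q-1}\ge g^{-H}$. The second discarding rule gives $s_{i+1}\ge s_i/g$. Also $s_H\le1$.

If $s_{i+1}>g^4s_i$ holds at $k$ depths, then $1\ge g^{-H}g^{4k}g^{-H}$, so $k\le H/2$. At any other depth, a cell $c$ attaining $s_i$ satisfies
$$\mu_{V_{i+1}}(x,h)\le g^{\,4-28(\operatorname{pos}(c)-\operatorname{pos}(h))}\,\mu_{V_i}(x,c)\qquad\text{for all }h\in F_{V_{i+1}}(\tau,x).$$
This implies (G4).

The lists $F_{V_i}(\tau,x)$ grow with $i$ and have length at most $q$, so (G2) fails at no more than $q$ depths. For each $c\in P(\tau,x)$ the value $\lambda_{V_i}(c)$ is non-increasing in $i$, so (G3) fails at no more than $q$ depths.

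The pair is therefore good at $H/2-2q\ge H/3$ or more depths. By averaging, some depth has good mass at least $(1/25-o(1))L/3\ge L/100$. ∎

## 6. A short description of future collisions

Let $J$ be a child of $V$, and let $B\subseteq[N]\times[S]$. Say that $(\sigma,x)$ is *caught by $(J,B)$* if $\sigma\in V$, $\sigma$ precedes $J$, and $(x,c)\in B$ for some $c\in F_V(\sigma,x)$.

**Lemma 3.** There is a fixed rule that computes a set $B(J,\xi)\subseteq[N]\times[S]$ from a non-root node $J$, a bit string $\xi$, the string $R$, and the server memory at the start of the parent of $J$. It has the following property.

Fix any run and any light non-leaf node $V$. Put $\ell=|V|$, and let $G_V$ be the mass of the pairs that are good at $V$. Then there are strings $\xi_J$ of length at most $\ell/g^7$, one for each light child $J$, such that the sets $B_J=B(J,\xi_J)$ satisfy:

* **(a)** If $(x,c)\in B_J$, then $c\in P(\tau,x)$ for some $\tau\in J$.
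* **(b)** $\displaystyle\sum_J\operatorname{mass}\{\text{pairs caught by }(J,B_J)\}\ \ge\ \beta g^{-6}\,(G_V-o(\ell))$.

*Proof.* The run is fixed throughout. The random choices below serve only to show that suitable strings exist.

Put $a=\ell/\beta\ge m$, the length of a child. The letter $J$ always denotes a light child of $V$. Let $W$ be the set of cells probed by actual reads in $V$, so that $|W|\le g\ell$. Let $W_J\subseteq W$ consist of the cells probed in $V$ before $J$.

### Step 1: Simulation from stale memory

The *transcript* of $J$ consists of its index among the children, the client state at its start, its requests, and the contents returned by its actual probes. It has $O(g^2a)$ bits. Together with $R$, it allows us to replay $J$.

For $\tau\in J$, simulate the first $q$ probes of $(\tau,x)$ from the true client state at time $\tau$, as follows.

* For a cell that an actual read in $J$ has probed before $\tau$, use its true current content, known from the replay.
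* For any other cell, use its content at the start of $V$.

Let $\operatorname{Sim}(\tau,x)$ list the probed cells of the second kind, in order. The simulation can receive a wrong content only at a cell of $\operatorname{Sim}(\tau,x)\cap W_J$. This gives two facts.

* **(F1)** If $c\in\operatorname{Sim}(\tau,x)$ and no earlier cell of this list is in $W_J$, then $c\in P(\tau,x)$.
* **(F2)** If (G2) holds, then $\operatorname{Sim}(\tau,x)=F_J(\tau,x)$, and this list avoids $W_J$.

### Step 2: Removing unreliable simulations

The set $W_J$ is too large to describe. We construct a set $C_J$ with a short description that covers almost all simulated probes to $W_J$, yet is avoided by almost all good pairs.

Define
$$\tilde\lambda_J(c)=\operatorname{mass}\{(\tau,x):\tau\in J,\ c\in\operatorname{Sim}(\tau,x)\},\qquad b(c)=\sum_{J:\ \tilde\lambda_J(c)<\theta}\tilde\lambda_J(c).$$
Note that $\sum_c\tilde\lambda_J(c)\le qa$. Put each light child into a family $\mathcal J$ independently with probability $g^{-10}$, and let
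$$C=\Big\{c:\sum_{J\in\mathcal J}\tilde\lambda_J(c)\ge\theta\Big\}.$$

The sampled part of the sum $b(c)$ has mean $g^{-10}b(c)$ and variance at most $\theta g^{-10}b(c)$. If $b(c)\ge2g^{-2}$, this mean is at least $2\theta$, and Chebyshev's inequality gives $\Pr[c\notin C]\le4g^{-2}/b(c)$. So in all cases $b(c)\Pr[c\notin C]\le4g^{-2}$.

By two applications of Markov's inequality, we can fix $\mathcal J$ such that
$$|\mathcal J|\le3g^{-10}\beta=3g^{11},\qquad\sum_{c\in W\setminus C}b(c)\le12\ell/g .$$
Then $\theta|C|\le|\mathcal J|qa\le3qg^{-10}\ell$.

Let $E_J=\{c:\lambda_J(c)\ge\theta\text{ or }\tilde\lambda_J(c)\ge\theta\}$. This set has at most $2qa/\theta$ cells. Put
$$C_J=(C\setminus E_J)\cup(E_J\cap W_J).$$
For $\tau\in J$, let $Q(\tau,x)=\operatorname{Sim}(\tau,x)$ if that list avoids $C_J$. Otherwise let $Q(\tau,x)$ be empty.

A cell of $W_J\setminus C_J$ lies in neither $E_J$ nor $C$. Therefore
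$$\frac1N\sum_J\sum_{\tau\in J}\sum_x|Q(\tau,x)\cap W_J|\ \le\sum_{c\in W\setminus C}b(c)\ \le\ 12\ell/g.\tag{4}$$

Now suppose that a good pair has $Q(\tau,x)\ne F_J(\tau,x)$. By (F2), the list $F_J(\tau,x)$ contains a cell $c\in C\setminus E_J$. Then $\lambda_J(c)<\theta$, so $\lambda_V(c)<\theta$ by (G3). Hence
$$\operatorname{mass}\{\text{good pairs with }Q\ne F_J\}\le\theta|C|=o(\ell).\tag{5}$$

### Step 3: The set $B_J$

Fix $J$, and define
$$\nu(x,c)=\frac{|\{\tau\in J:c\in Q(\tau,x)\}|}{a},\qquad\text{so that}\qquad\sum_c\nu(x,c)\le q .$$
Let $I(x,c)$ be the set of $\tau\in J$ such that $c\in Q(\tau,x)$ and every earlier cell $h$ of that list has $\nu(x,h)\le g^{-22}\nu(x,c)$. Call $(x,c)$ *eligible* if $I(x,c)$ is nonempty and $|I(x,c)|\ge a\nu(x,c)/g$.

For eligible $(x,c)$, let $v_{x,c}(h)$ be the fraction of $\tau\in I(x,c)$ for which $h$ comes before $c$ in $Q(\tau,x)$. For a set $A$ of cells, write $v_{x,c}(A)=\sum_{h\in A}v_{x,c}(h)$.

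If $v_{x,c}(h)>0$, then $v_{x,c}(h)\le a\nu(x,h)/|I(x,c)|\le g^{-21}$. Also $\sum_hv_{x,c}(h)\le q$. Thus
$$\sum_hv_{x,c}(h)^2\le qg^{-21}.$$

Form $W'\subseteq W_J$ by keeping each cell independently with probability $g^{-10}$. Hoeffding's inequality gives
$$\Pr\Big[\,\big|g^{10}v_{x,c}(W')-v_{x,c}(W_J)\big|>\tfrac18\Big]\le2e^{-g/(32q)} .$$
There are at most $NS\le2^{2w}$ eligible $(x,c)$, and $w,q\le g^{1/3}$. By a union bound and Markov's inequality, we can fix $W'$ with $|W'|\le2g^{-9}\ell$ for which all these estimates are accurate to within $1/8$. Define
$$B_J=\{(x,c)\text{ eligible}:\ g^{10}v_{x,c}(W')\le3/8\}.$$
For eligible $(x,c)$ we then have
$$v_{x,c}(W_J)\le\tfrac14\ \Longrightarrow\ (x,c)\in B_J\ \Longrightarrow\ v_{x,c}(W_J)\le\tfrac12.\tag{6}$$

The quantity $v_{x,c}(W_J)$ is the average, over $\tau\in I(x,c)$, of the number of cells of $W_J$ before $c$ in $Q(\tau,x)$. If $(x,c)\in B_J$, some $\tau\in I(x,c)$ therefore has no such cell. Then (F1) gives $c\in P(\tau,x)$. This proves (a).

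The string $\xi_J$ lists the transcripts of $J$ and of the children in $\mathcal J$, together with the sets $E_J$, $E_J\cap W_J$ and $W'$. Its length is
$$O(g^{11}\cdot g^2a)+O(qg^{12}aw)+O(g^{12}aw)=O(g^{13}a),$$
which is at most $g^{14}a=\ell/g^7$.

Given $R$ and the memory at the start of $V$, the string determines $\operatorname{Sim}$ on $J$ and on the children in $\mathcal J$. It then determines, in turn, $C$, $C_J$, the lists $Q$ on $J$, the quantities $\nu$, $I$, $v$, and finally $B_J$. This procedure is the rule $B(J,\xi)$. On a malformed string it outputs the empty set.

### Step 4: Almost all pivots are in $B_J$

Let $\operatorname{Occ}(x,c)=\{\sigma\in V:c\in F_V(\sigma,x)\}$, a set of size $\ell\mu_V(x,c)$. Discard a good pair $(\tau,x)$ with $\tau\in J$ if any of the following holds. Here $\nu$ and $I$ refer to $J$.

1. $Q(\tau,x)\ne F_J(\tau,x)$.
2. Some $h\in F_J(\tau,x)$ has $\mu_J(x,h)<\nu(x,h)/g$.
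3. Some $c\in Q(\tau,x)$ has $\nu(x,c)<\mu_V(x,c)/g$.
4. $\tau\in I(x,c)$ for some $(x,c)$ that is not eligible.
5. $\tau\in I(x,c)$ for some eligible $(x,c)\notin B_J$.
6. For some $c$, the time $\tau$ is among the first $\lfloor|\operatorname{Occ}(x,c)|/g\rfloor$ elements of $\operatorname{Occ}(x,c)$.

Rule 1 discards mass $o(\ell)$, by (5).

For fixed $J$ and $x$, rules 2, 3 and 4 discard at most $\sum_ha\nu(x,h)/g$, $\sum_ca\mu_V(x,c)/g$ and $\sum_ca\nu(x,c)/g$ times, respectively. Each sum is at most $qa/g$. So each of these rules discards mass at most $q\ell/g$. By (2), the same bound holds for rule 6.

In rule 5, implication (6) gives $|I(x,c)|<4\sum_{\tau\in I(x,c)}|Q(\tau,x)\cap W_J|$. For fixed $x$, each $\tau$ belongs to at most $q$ of the sets $I(x,c)$. By (4), rule 5 discards mass at most $48q\ell/g$.

The surviving good pairs thus have mass at least $G_V-o(\ell)$.

Let $(\tau,x)$ survive, let $c$ be its pivot, and write $\mu=\mu_V(x,c)$. For every $h$ before $c$ in $Q(\tau,x)=F_J(\tau,x)$, rule 2, (G4) and rule 3 give
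$$\nu(x,h)\le g\,\mu_J(x,h)\le g^{-23}\mu\le g^{-22}\nu(x,c).$$
So $\tau\in I(x,c)$. Rules 4 and 5 now imply that $(x,c)\in B_J$.

By rule 6, at least $\ell\mu/g-1$ elements of $\operatorname{Occ}(x,c)$ precede $\tau$. At most $a\mu_J(x,c)$ of them lie in $J$. Since $c\in F_J(\tau,x)$, (G4) gives $1\le a\mu_J(x,c)\le g^{-17}\ell\mu$. Hence
$$\text{at least }\ \ell\mu_V(x,c)/(2g)\ \text{ elements of }\operatorname{Occ}(x,c)\text{ precede }J.\tag{7}$$

### Step 5: Counting

Fix $J$ and $x$. Suppose that $n$ pairs $(\tau,x)$ with $\tau\in J$ survive, and let $\Pi$ be the set of their pivots. By (G4),
$$n\le\sum_{c\in\Pi}a\mu_J(x,c)\le g^4a\sum_{c\in\Pi}\mu_V(x,c).$$
If $c\in\Pi$ and $\sigma\in\operatorname{Occ}(x,c)$ precedes $J$, then $(\sigma,x)$ is caught by $(J,B_J)$. Each $\sigma$ arises from at most $q$ cells. By (7), the number of caught pairs with this $x$ is at least
$$\frac1q\sum_{c\in\Pi}\frac{\ell\mu_V(x,c)}{2g}\ \ge\ \frac{\beta n}{2qg^5}\ \ge\ \beta g^{-6}n .$$
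Summing over $J$ and $x$ and dividing by $N$ proves (b). ∎

## 7. The distinguisher

We use a standard tail bound. Let $Y_1,Y_2,\dots$ be a finite adapted sequence of indicators, with conditional means $p_1,p_2,\dots$. The conditional expectation of $e^{-Y_j}$ is $1-(1-e^{-1})p_j\le e^{-p_j/2}$. So $\exp(\sum_j(p_j/2-Y_j))$ has expectation at most $1$, and Markov's inequality gives
$$\Pr\Big[\sum_jY_j\le\tfrac12\sum_jp_j-k\Big]\le e^{-k}.\tag{8}$$

### Many actual requests are caught

Fix a node $V$ of length $\ell$, a child $J$, and a string $\xi$ of length at most $\ell/g^7$. The set $B(J,\xi)$ is determined by the past at the start of $V$. So for each $\sigma\in V$, the set of $x$ for which $(\sigma,x)$ is caught by $(J,B(J,\xi))$ is determined by the past at time $\sigma$. By (1) and (8),
$$|\{\sigma:(\sigma,z_\sigma)\text{ is caught}\}|\ \ge\ \tfrac14\operatorname{mass}\{\text{caught pairs}\}-2\ell/g^7,\tag{9}$$
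except with probability at most $e^{-2\ell/g^7}$.

For each $J$ there are at most $2^{\ell/g^7+1}$ strings, and $\ell/g^7\ge g$. The tree has at most $2N$ nodes. Hence, with probability at least $1-4Ne^{-g}=1-o(1)$, inequality (9) holds for **all** $J$ and $\xi$ simultaneously. In particular, it then holds for the strings of Lemma 3, even though they depend on the whole run.

With probability at least $1/10-o(1)$, this event and the event of Lemma 1 both occur. Consider such a run, and take the depth $i$ from Lemma 2. Let $\ell$ be the length of the nodes at that depth.

Apply Lemma 3 to every light node at depth $i$, and sum (9) over their light children. There are at most $\beta L/\ell$ such children. The number of $(J,\sigma)$ for which $(\sigma,z_\sigma)$ is caught by $(J,B_J)$ is therefore at least
$$\frac{\beta}{4g^6}\Big(\frac L{100}-o(L)\Big)-\frac{2\beta L}{g^7}\ \ge\ 8gL.\tag{10}$$

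For times $\sigma<\tau$, call $(\sigma,\tau)$ *dangerous* if there are a node $V$ containing both times and a cell $c\in P(\tau,z_\sigma)$ such that $\sigma$ is the first actual read in $V$ to probe $c$. This property is determined by the past at time $\tau$.

By Lemma 3(a), each $(J,\sigma)$ counted in (10) gives a dangerous $(\sigma,\tau)$ with $\tau\in J$. The intervals $J$ are disjoint, so these are distinct. Thus
$$\Pr[\text{at least }8gL\text{ of the }(\sigma,\tau)\text{ are dangerous}]\ge\tfrac1{10}-o(1).\tag{11}$$

### The test

In an access pattern, say that $\sigma<\tau$ is *linked* to $\tau$ if, for some node $V$ containing both times, one of the first $q$ probes of read $\tau$ goes to a cell that was first probed within $V$ by read $\sigma$.

The test knows the pointers $u$. It outputs $1$ if $u_\tau$ is linked to $\tau$ for at least $g$ times $\tau$. It is computable by a polynomial-size circuit.

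*On the sequence $z$.* If $(u_\tau,\tau)$ is dangerous, then $z_\tau=z_{u_\tau}$, and so $u_\tau$ is linked to $\tau$. Given the past at time $\tau$, the probability that $(u_\tau,\tau)$ is dangerous is
$$p_\tau=\frac{|\{\sigma:(\sigma,\tau)\text{ is dangerous}\}|}{2L}.$$
By (11), $\sum_\tau p_\tau\ge4g$ with probability at least $1/10-o(1)$. Applying (8) with $k=g$, the test outputs $1$ with probability at least $1/10-o(1)$.

*On the sequence $y$.* The pointers are independent of the access pattern. At most $q(H+1)$ times are linked to any given $\tau$, one for each choice of probe and node. So the expected number of $\tau$ with $u_\tau$ linked to $\tau$ is at most $q(H+1)/2\le g^{2/3}$. By Markov's inequality, the test outputs $1$ with probability $o(1)$.

The advantage is at least $1/10-o(1)>1/100$. By averaging, some fixed $D$, $u$ and $z$ achieve this advantage, which contradicts obliviousness. This proves Theorem 1. ∎

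## 8. Very large items: proof of Theorem 2

As in [WW18], we store a secretly permuted codeword and reshuffle it periodically. The code uses the idea of blind interference alignment [GWJ11].

**The code.** Choose $d<k\le2d$ with $\binom kd\ge N$. Assign distinct $d$-element sets $A_x\subseteq[k]$ to the items. Put $p=8d$, $K=p^d$ and $S=p^k$, and take any $w\ge\log S$.

Among the functions $[p]^d\to\mathbb F_2$, let $Z$ be the span of those that ignore at least one coordinate. Then $\dim Z\le dp^{d-1}=K/8$. Let $Z^+$ be the set of functions within Hamming distance $K/16$ of $Z$. The binary entropy of $1/16$ is below $0.34$, so $|Z^+|<2^{K/2}$.

There is a subspace $\mathcal U$ of dimension $K/2$ with $\mathcal U\cap Z^+=\{0\}$. Indeed, while $\dim\mathcal U<K/2$, we can extend $\mathcal U$ by a vector outside $\mathcal U+Z^+$.

Represent a $(K/2)$-bit item $x$ as a function $f_x\in\mathcal U$, and define
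$$\Phi(t)=\sum_xf_x(t|_{A_x})\qquad\text{for }t\in[p]^k .$$
Run $w$ copies of this code in parallel. Each position $t$ then fills one cell, and items have $r=wK/2$ bits.

An *$x$-subcube* is a set of $K$ positions obtained by fixing the coordinates outside $A_x$. For $x'\ne x$, the set $A_{x'}$ misses a coordinate of $A_x$. So on an $x$-subcube, $\Phi$ equals $f_x$ plus an element of $Z$. This determines $f_x$ even if $K/16$ positions are erased, because two candidates would differ by an element of $\mathcal U\cap Z^+$.

**The scheme.** Work in phases of $\lceil S/(16K)\rceil$ reads. In each phase, $\Phi$ is stored under a fresh uniform permutation taken from $R$. The client remembers the requests of the current phase, which takes $O(r)$ bits because $S/K\le K$.

Before each read, at most $S/16$ positions have been used in the phase. The $x$-subcubes partition all positions, so one of them has at most $K/16$ used positions. To read $x$, the client probes the unused positions of the first such subcube. It pads with other unused positions, in a fixed order, to exactly $K$ probes, and then decodes $f_x$.

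The last read of a phase afterwards probes every cell that it has not itself probed, in order of address. It rewrites the memory under the next permutation.

Before this final scan, the positions probed in a phase are distinct and depend only on the requests. Their addresses therefore form a uniformly random sequence of distinct cells, whatever the requests are. The scan is a function of that sequence. So the scheme is perfectly oblivious, and its amortized cost is at most $17K=O(r/w)$ probes.

**Parameters.** Taking $(k,d)=(N,N-1)$ gives $K=N^{O(N)}$ and $Sw\le16Nr$. Taking $d=\lceil\log N\rceil$ and $k=2d$ gives $K=N^{O(\log\log N)}$. ∎
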